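\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{fact}{Fact}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\QII}{\mathcal Q^{\parallel}}
\newcommand{\RIIp}{\mathcal R^{\parallel,\mathrm{pub}}}
\newcommand{\TS}{\mathit{TS}}
\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cB}{\mathcal B}
\newcommand{\E}{\mathop{\mathbf E}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Bare quantum simultaneity versus shared randomness:\\
an exponential separation for a total function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
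\maketitle

\begin{abstract}
A total Boolean function on $n$-bit inputs is constructed that can be computed with simultaneous quantum messages of $O(\log n)$ qubits and no shared resources, whereas classical simultaneous messages must be $n^{\Omega(1)}$ bits long, even with unlimited shared randomness.
\end{abstract}

\section{Introduction}

A demonstration that quantum devices can do more than classical ones is more convincing when it comes with fewer qualifications. Communication complexity removes the most serious qualification, since its lower bounds rest on no unproven assumptions. Others may remain: the quantum parties may need to interact or to share entanglement, the classical parties may be denied a resource as cheap as a common random string, or the advantage may appear only on inputs that satisfy a promise. This work gives an exponential separation for simultaneous messages with none of these three qualifications.

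We use the following terms.
\begin{itemize}
\item In \emph{simultaneous message passing (SMP)}, Alice and Bob hold one part of the input each. Each of them sends a single message to a \emph{referee}, who must produce the answer.
\item An SMP protocol is \emph{bare} if the participants share neither randomness nor entanglement.
\item A \emph{total function} prescribes the answer for every pair of inputs. A \emph{partial function} does so only for the pairs that satisfy a promise. A \emph{relation} may allow several answers.
\item A protocol is \emph{efficient} if its cost is poly-logarithmic in the input length $n$.
\end{itemize}

The earlier separations closest to ours are these.
\begin{itemize}
\item In 2001 Buhrman, Cleve, Watrous and de Wolf~\cite{BCWW01} computed a \emph{total function}, equality, by a bare quantum SMP protocol of cost $O(\log n)$. Bare classical protocols need $\Omega(\sqrt n)$ bits~\cite{NS96}, but with shared randomness $O(1)$ bits suffice.
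\item In 2004 Bar-Yossef, Jayram and Kerenidis~\cite{BJK04} found a \emph{relation} for which the exponential advantage of quantum SMP survives shared randomness on the classical side.
\item In 2017 Gavinsky~\cite{G17} achieved this for a \emph{partial function}, with $O(\log^2n)$ qubits against $\widetilde\Omega(\sqrt n)$ bits.
\item In 2019 Gavinsky~\cite{G19} separated bare quantum SMP from classical two-way communication by a \emph{relation}. G\"o\"os, Gur, Jain and Li~\cite{GGJL25} later did so by a total search problem with efficiently verifiable answers.
\item In 2026 Gavinsky~\cite{G26a} obtained an exponential quantum advantage for a \emph{total function}, and Le Gall~\cite{LG26} improved its parameters. The quantum protocols in these works are \emph{interactive}.
\item In November 2026 Gavinsky~\cite{G26b} gave a \emph{total function} with a \emph{quadratic} advantage for simultaneous messages: $O(\sqrt n)$ qubits against $\Omega(n)$ bits. The classical bound holds with shared randomness, and even for one-way protocols.
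\end{itemize}

The first of the two questions that conclude~\cite{G19} has thus remained open:
\begin{itemize}
\item Is there a total function that has an efficient bare quantum SMP protocol, but no efficient classical SMP protocol with shared randomness?
\end{itemize}
We answer it affirmatively. Write $\QII$ and $\RIIp$ for the complexities in these two models.

\begin{theorem}\label{t_main}
There are a constant $\gamma>0$ and a family of total functions $\TS:\{0,1\}^n\times\{0,1\}^n\to\{0,1\}$ such that
\[
\QII(\TS)\in O(\log n)\qquad\text{and}\qquad\RIIp(\TS)\in\Omega(n^{\gamma}).
\]
\end{theorem}

Up to the constant in the exponent, no gap can be larger: a quantum SMP protocol of cost $s$ is simulated by sending descriptions of the two density matrices, which takes $2^{O(s)}$ bits. Our gap has the form $s$ versus $2^{\Omega(s)}$, whereas the gap of~\cite{G17} for a partial function is $s$ versus $2^{\Omega(\sqrt s)}$.

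The function is called \emph{Twisted Singularity}. It asks whether the difference of two $3\times3$ matrices over an algebraic function field is singular, after one of them has been transformed in a way that neither player knows. Combining a permutation of coordinates with a small-bias translation is an idea from~\cite{G17}. Using products of codewords to make a condition on shared data checkable is in the spirit of fully linear PCPs~\cite{BBCGI19}, on which~\cite{LG26} relies. The main new tool is Theorem~\ref{t_pos}, which lets us analyse algebraic noise on a code as though the coordinates of the code were independent.

\section{Preliminaries}

We write $[m]=\{1,\dots,m\}$. Expectations over finite sets, and the norms $\|\cdot\|_2$ and $\|\cdot\|_4$ of functions on such sets, refer to the uniform distribution unless another one is named. The Euclidean norm of a vector $v$ is $|v|$.

For algebraic function fields we follow~\cite{St09}. If $P$ is a place, then $v_P$ is its valuation, and $\mathfrak m_P^{e}$ is the set of functions with $v_P\ge e$. If $E=\sum_PE_P\,P$ is a divisor, then $\cL(E)$ is the space of functions $u$ with $v_P(u)\ge-E_P$ for all $P$. A non-zero element of $\cL(E)$ vanishes at no more than $\deg E$ rational places outside the support of an effective $E$.

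We need curves with many rational points and a large group that acts freely. Serre's class field towers~\cite{Se83} provide them, through the following criterion (see~\cite{Sc92} or~\cite[Section~2.7]{NX01}).

\begin{fact}[Golod--Shafarevich criterion]\label{f_GS}
Let $\cF_0$ be a function field of genus greater than $1$ with full constant field $\F_q$, where $q$ is odd, and let $\Sigma$ be a non-empty set of its rational places. Suppose that $\cF_0$ has an unramified Galois extension with group $(\mathbb Z/2)^d$ in which all places of $\Sigma$ split completely, and that $d\ge2+2\sqrt{|\Sigma|+1}$. Then the maximal unramified pro-$2$ extension of $\cF_0$ in which all places of $\Sigma$ split completely is infinite.
\end{fact}

The next lemma is an instance of Serre's construction. The constants are not optimised.

\begin{lemma}\label{l_curve}
There is a prime power $q$ such that for every power of two $N$ there exist:
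\begin{itemize}
\item a function field $\cF$ of genus $100N+1$ with full constant field $\F_q$;
\item a group $G$ of $N$ automorphisms of $\cF$ over $\F_q$, such that the stabiliser of every place $P$ has order at most $\deg P$;
\item a $G$-invariant set $S$ of $9099N$ rational places, and a $G$-invariant effective divisor $H$ of degree $N$ whose support is disjoint from $S$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix a prime $p>5000$ and let $q=p^2$. Take disjoint $X,Y\subset\F_p$ with $|X|=204$ and $|Y|=4550$, and fix $a_0\in X$. The hyperelliptic field $\cF_0=\F_q\big(t,\sqrt{\prod_{a\in X}(t-a)}\big)$ has genus $101$. It is contained in
\[
\cF_1=\F_q\Big(t,\ \sqrt{(t-a)(t-a_0)}:\ a\in X\setminus\{a_0\}\Big),
\]
which has Galois group $(\mathbb Z/2)^{203}$ over $\F_q(t)$. Only the places $t=a\in X$ ramify in $\cF_1$. Their ramification index is $2$, since tame inertia groups are cyclic, and they already ramify in $\cF_0$. So $\cF_1/\cF_0$ is unramified, with group $(\mathbb Z/2)^{202}$.

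Every element of $\F_p$ is a square in $\F_q$, so the places $t=b\in Y$ split completely in $\cF_1$. Let $\Sigma$ consist of the $9100$ places of $\cF_0$ above them. As $202\ge2+2\sqrt{9101}$, Fact~\ref{f_GS} applies.

An infinite pro-$2$ group has a finite quotient of every order $N=2^e$. Hence there is an unramified Galois extension $\cF/\cF_0$ of degree $N$ in which $\Sigma$ splits completely; let $G$ be its Galois group. The field $\cF$ has rational places, so its constant field is $\F_q$, and its genus is $100N+1$ by the Hurwitz formula. In an unramified extension the order of the stabiliser of $P$ is the relative degree of $P$, which is at most $\deg P$. Let $H$ be the sum of the places above one element of $\Sigma$, and let $S$ be the set of places above the others.
\end{proof}

Fix $q$ once and for all. The parameter $N$ will tend to infinity. For the field $\cF$, the theorems of Riemann--Roch and Clifford give
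\begin{equation}\label{e_RR}
\dim\cL(E)=\deg E-100N\ \text{ if }\deg E>200N,\qquad
\dim\cL(E)\le100N+1\ \text{ otherwise.}
\end{equation}

\section{Communication complexity}

In a $\QII$-protocol each player prepares a quantum state that depends on that player's input, and the referee measures the two states jointly. In an $\RIIp$-protocol the messages are classical, and all three participants see a random string of unlimited length that is independent of the input. In both models the answer must be correct with probability at least $2/3$ on every input, and the cost is the total length of the messages. We take classical messages to be of fixed length, which changes the cost by at most two bits.

\subsection{The Twisted Singularity problem}

With $\cF,G,S,H$ as in Lemma~\ref{l_curve}, put
\[
D_1=201H,\qquad D_2=402H,\qquad D=D_1+D_2,\qquad \cC=\cL(D)^{3\times3}.
\]
By~\eqref{e_RR}, $\cC$ is a space of dimension $\Theta(N)$ over $\F_q$. The group $G$ acts on it entrywise. Let $\Gamma=\cC\rtimes G$. An element $\alpha=(\sigma,\tau)$ of $\Gamma$, where $\sigma\in G$ and $\tau\in\cC$, acts on $\cC$ by $\alpha x=\sigma x+\tau$. We call it a \emph{twist}.

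There are exponentially many twists, so we select a table of polynomial size that imitates a uniformly random one.

\begin{lemma}\label{l_table}
There are $m\in N^{O(1)}$ and twists $(\alpha_{ij})_{i,j\in[m]}$ with the following property. For every unitary representation $\rho$ of $\Gamma$ and all vectors $U_i,V_j$ of norm at most $1$,
\[
\Big|\E_{i,j}\ip{\rho(\alpha_{ij})U_i}{V_j}-\E_{i,j}\ \E_{\alpha\in\Gamma}\ip{\rho(\alpha)U_i}{V_j}\Big|\le\frac4N.
\]
\end{lemma}

\begin{proof}
By Hoeffding's inequality and a union bound, there is a multiset $\cB\subseteq\cC$ of size $O(N^3)$ on which every non-trivial additive character of $\cC$ has average at most $1/N$ in absolute value.\footnote{Explicit small-bias sets go back to Naor and Naor~\cite{NN93}.} Decomposing the restriction of $\rho$ to $\cC$ into characters shows that $\E_{\tau\in\cB}\rho(\tau)$ is within $1/N$ of $\E_{\tau\in\cC}\rho(\tau)$ in operator norm. Multiply both by $\E_{\sigma\in G}\rho(\sigma)$. We find that the average of $\rho$ over the list $G\times\cB$ is within $1/N$ of $\Pi=\E_{\alpha\in\Gamma}\rho(\alpha)$.

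Let $s$ be the length of this list, and choose a prime $\ell\in[Ns,2Ns]$. Repeat the list cyclically to obtain twists $\beta_h$ indexed by $h\in\F_\ell$. Then $\E_h\rho(\beta_h)$ is within $3/N$ of $\Pi$. Let $m=\ell^4$, identify $[m]$ with $\F_\ell^4$, and define $\alpha_{ij}=\beta_{i\cdot j}$.

Let $\omega$ be a primitive $\ell$-th root of unity and expand $\rho(\beta_h)=\sum_{\xi\in\F_\ell}\omega^{\xi h}C_\xi$. Here $\|C_\xi\|\le1$ and $C_0=\E_h\rho(\beta_h)$. For $\xi\ne0$ the matrix $(\omega^{\xi\,i\cdot j})_{i,j}$ has norm $\sqrt m$, so
\[
\Big|\E_{i,j}\omega^{\xi\,i\cdot j}\ip{C_\xi U_i}{V_j}\Big|\le m^{-1/2}=\ell^{-2}.
\]
These terms contribute at most $1/\ell\le1/N$ in total.
\end{proof}

\begin{definition}[Twisted Singularity]
Alice receives $(i,x)\in[m]\times\cC$, and Bob receives $(j,y)\in[m]\times\cC$. The value is
\[
\TS\big((i,x),(j,y)\big)=
\begin{cases}
1&\text{if }\det(\alpha_{ij}x-y)=0\text{ in }\cF;\\
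0&\text{otherwise.}
\end{cases}
\]
\end{definition}

The function is total. Given a large $n$, take the largest $N$ for which $m|\cC|\le2^n$ and fix a surjection from $\{0,1\}^n$ onto $[m]\times\cC$. This gives a function on $n$-bit inputs, with $N\in\Theta(n)$.

\subsubsection*{Intuition behind the $\TS$ problem}

A determinant that is non-zero in $\cF$ is non-zero at most places of $S$. So the problem has a gap although it has no promise, and it is enough to compare $\alpha_{ij}x$ with $y$ at a random place. A quantum player can send all the places in superposition and leave the twist to the referee.

Classical players could try three things, and the definition is designed to defeat each of them.
\begin{itemize}
\item They could send values at random places. These are useful only if $\sigma$ maps one of Alice's places to one of Bob's, and neither player knows $\sigma$.
\item They could send statistics that are invariant under $G$, such as Hamming weights. The translation $\tau$ makes these uncorrelated.
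\item They could send hash values that depend on the whole input. These are destroyed by noise: the answer is still $1$ when $y$ differs from $\alpha_{ij}x$ by a random matrix of rank two.
\end{itemize}

The difficulty is to rule out everything else. If the noise acted independently on independent coordinates, we could increase it gradually and bound the effect of each small step. Our noise cannot be varied in this way, because the gap excludes the intermediate error rates. We will therefore move the protocol to a product space. The messages become low-degree polynomials there, which may take negative values, and the crucial point is to show that they stay bounded in the right norm.

\section{Solving $\TS$ with simultaneous quantum messages}

For $x\in\cC$ and $P\in S$, let $x(P)\in\F_q^{3\times3}$ be the value of $x$ at $P$. Then $(\sigma x)(\sigma P)=x(P)$. Let $Z$ be the set of singular matrices in $\F_q^{3\times3}$; its size is a constant.

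\paragraph{A protocol for $\TS$.}
Alice sends $i$, Bob sends $j$, and they also send $t$ copies of, respectively,
\[
\ket{\phi_x}=\frac1{\sqrt{|S|}}\sum_{P\in S}\ket P\ket{x(P)}
\qquad\text{and}\qquad
\ket{\psi_y}=\frac1{\sqrt{|S||Z|}}\sum_{P\in S}\sum_{z\in Z}\ket P\ket{y(P)+z}.
\]
The referee looks up $\alpha_{ij}=(\sigma,\tau)$ and applies the permutation
\[
\ket P\ket w\mapsto\ket{\sigma P}\ket{w+\tau(\sigma P)}
\]
to each of Alice's states, which turns it into $\ket{\phi_{\alpha_{ij}x}}$. He then performs $t$ swap tests~\cite{BCWW01} against Bob's states, and accepts if the fraction of successes exceeds $\frac12+\frac1{4|Z|}$.

\paragraph{Correctness.}
Let $d=\det(\alpha_{ij}x-y)\in\cL(3D)$. Then
\[
\langle\phi_{\alpha_{ij}x}|\psi_y\rangle=|Z|^{-1/2}\Pr_{P\in S}[d(P)=0].
\]
The probability on the right is $1$ if $d=0$. Otherwise it is at most $\deg(3D)/|S|=1809/9099<1/5$. A swap test therefore succeeds with probability $\frac12+\frac1{2|Z|}$ in the first case, and with probability at most $\frac12+\frac1{50|Z|}$ in the second. A constant $t$ makes the error smaller than any prescribed constant. The labels and the states take $O(\log N)$ qubits each.

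\begin{corollary}\label{c_upper}
$\QII(\TS)\in O(\log n)$.
\end{corollary}

\section{Polynomials on product spaces}\label{s_poly}

In this section $\Omega=\prod_{P\in I}\Omega_P$ is an arbitrary finite product of finite sets. None of the bounds depends on $|I|$ or on the sizes of the factors. See~\cite[Chapter~8]{O14} for background.

Let $\mathrm E_P$ be the operator of averaging over coordinate $P$, and let $\nabla_P=\mathrm{Id}-\mathrm E_P$. These are commuting orthogonal projections. Every function has an orthogonal decomposition $f=\sum_{J\subseteq I}f^{=J}$, where $\nabla_Pf^{=J}$ equals $f^{=J}$ for $P\in J$ and vanishes for $P\notin J$. We say that $f$ has \emph{degree at most $k$} if $f^{=J}=0$ whenever $|J|>k$. Equivalently, $f$ is a sum of functions of at most $k$ coordinates each.

For $z\in\mathbb C$, the operator $T_z=\prod_P(\mathrm E_P+z\nabla_P)$ multiplies $f^{=J}$ by $z^{|J|}$. If $z\in[0,1]$, then $T_zf(w)=\E[f(w')\mid w]$, where $w'$ is obtained from $w$ by keeping each coordinate with probability $z$ and resampling it otherwise. For uniform $w$ we call $(w,w')$ a \emph{$z$-correlated pair}; its distribution is symmetric.

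Let $M=2^c$. For $f=(f_a)_{a\in[M]}:\Omega\to\R^M$, write $\nabla f_a=(\nabla_Pf_a)_{P\in I}$ and
\[
\Lambda_f(w)=\sum_a|f_a(w)|,\qquad
\Delta_f(w)=\sum_a|\nabla f_a(w)|,\qquad
\|f\|_*=\|\Lambda_f\|_2.
\]
The operators $\mathrm E_P$ and $T_z$, for $z\in[0,1]$, are contractions in the norm $\|\cdot\|_*$. If $f(w)$ is the distribution of a $c$-bit message, then $\|f\|_*=1$.

\begin{fact}[Markov's inequality for polynomials, see~\cite{BE95}]\label{f_Markov}
If $Q$ is a univariate polynomial of degree at most $k$ with coefficients in a real normed space, then $\max_{[0,1]}\|Q'\|\le2k^2\max_{[0,1]}\|Q\|$.
\end{fact}

The vector-valued form follows from the scalar one by applying linear functionals. Its use with the noise operator is standard~\cite{FHKL16,EI20}. The formula for the gradient in the next proof is of the kind used in~\cite{IHV20}.

\begin{lemma}\label{l_smooth}
Let $f:\Omega\to\R^M$ have degree at most $k\ge1$. Then:
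\begin{enumerate}
\item[(a)] $\|f-T_{1-t}f\|_*\le2k^2t\,\|f\|_*$ for all $t\in[0,1]$;
\item[(b)] $\big\|\sum_Pv_P\nabla_Pf\big\|_*\le4k^2\max_P|v_P|\cdot\|f\|_*$ for all $v\in\R^I$;
\item[(c)] $\|\Delta_f\|_2\le8k^2\sqrt{c+1}\,\|f\|_*$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), apply Fact~\ref{f_Markov} to $z\mapsto T_zf$.

For (b), suppose first that $v\in[0,1]^I$. The polynomial $s\mapsto\prod_P(\mathrm{Id}-sv_P\nabla_P)f$ has degree at most $k$, and its norm is at most $\|f\|_*$ on $[0,1]$. Its derivative at $0$ is $-\sum_Pv_P\nabla_Pf$, so this has norm at most $2k^2\|f\|_*$. A general $v$ is rescaled and split into positive and negative parts.

For (c), let $t=1/(4k^2)$ and $s=1-t$. Write $f=T_sh$, where $h$ has degree at most $k$. By (a), $\|h\|_*\le\|f\|_*+\|h\|_*/2$, so $\|h\|_*\le2\|f\|_*$. Let $(w,w')$ be an $s$-correlated pair, and let $\eta_P\in\{0,1\}$ indicate that coordinate $P$ was kept. If $\tilde h$ is the result of applying $T_s$ to $h$ in all coordinates except $P$, then
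\[
\E[h(w')(\eta_P-s)\mid w]=st\,\big(\tilde h(w)-\mathrm E_P\tilde h(w)\big)=t\,\nabla_Pf(w).
\]
Fix $w$, and choose unit vectors $v_a\in\R^I$ with $\ip{v_a}{\nabla f_a(w)}=|\nabla f_a(w)|$. Put $Y=\max_a|\sum_Pv_{a,P}(\eta_P-s)|$. Hoeffding's inequality gives $\Pr[Y^2>u]\le2Me^{-2u}$, so $\E Y^2\le(\ln(2M)+1)/2\le c+1$. Therefore
\[
t\,\Delta_f(w)\le\E[\Lambda_h(w')\,Y\mid w]\le\sqrt{c+1}\;\E[\Lambda_h(w')^2\mid w]^{1/2}.
\]
Square and average over $w$.
\end{proof}

We also need to approximate $T_{1-t}u$ by a polynomial in $L^4$. The next lemma is a dual form of the heat-smoothing estimates of Mendel and Naor~\cite{MN14} on the Boolean cube; the use of a conformal map follows Eskenazis and Ivanisvili~\cite{EI20}. We give a proof for general product spaces.

\begin{lemma}\label{l_approx}
There is an absolute constant $\beta\in(0,1)$ such that for every $u:\Omega\to\R$, every $t\in(0,1)$ and every integer $d\ge0$, some real $p$ of degree at most $d$ satisfies
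\[
\|T_{1-t}u-p\|_4\le t^{-1/\beta}\exp(-d\,t^{1/\beta})\,\|u\|_4.
\]
\end{lemma}

\begin{proof}
First we find $\kappa>0$ such that $T_z$ is a contraction on complex $L^4$ whenever
\begin{equation}\label{e_domain}
|z-x|\le\kappa(1-x)\quad\text{for some }x\in[0,1].
\end{equation}
It suffices to treat one coordinate. Write a complex function as $b+h$, where $b$ is a constant and $\E h=0$, and let $W=\E[|b|^2|h|^2+|h|^4]$. Then
\[
\Phi(z):=\E|b+zh|^4=|b|^4+\E\Big[2|b|^2|zh|^2+\big(2\operatorname{Re}(\bar bzh)+|zh|^2\big)^2\Big].
\]
This expression shows that $\Phi$ is $C_0W$-Lipschitz on the unit disc, for an absolute constant $C_0\ge1$. The inequality $(y_1+y_2)^2\ge y_2^2/5-y_1^2/4$ for real $y_1,y_2$ gives $\Phi(1)-\Phi(0)\ge W/5$. By convexity, $\Phi(x)\le\Phi(1)-(1-x)W/5$ for $x\in[0,1]$. So $\Phi(z)\le\Phi(1)$ under~\eqref{e_domain} with $\kappa=1/(5C_0)$.

Now let $\varphi(\xi)=1-(1-\xi)^\beta$ for $|\xi|<1$. Write $(1-\xi)^\beta=\varrho e^{\mathrm i\theta}$, so that $\varrho\le2^\beta$ and $|\theta|\le\beta\pi/2$. With $x=1-\min\{\varrho,1\}$,
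\[
|\varphi(\xi)-x|\le(2^\beta\beta\pi/2+2^\beta-1)(1-x).
\]
Hence, for a small enough $\beta$, all values of $\varphi$ satisfy~\eqref{e_domain}.

Expand $T_{\varphi(\xi)}u=\sum_{e\ge0}u_e\xi^e$. The functions $u_e$ are real. Since $\varphi(0)=0$, the degree of $u_e$ is at most $e$. Cauchy's estimate gives $\|u_e\|_4\le\|u\|_4$. For $\xi_0=1-t^{1/\beta}$ we have $\varphi(\xi_0)=1-t$, and $p=\sum_{e\le d}u_e\xi_0^e$ has error at most $\xi_0^{d+1}\|u\|_4/(1-\xi_0)$.
\end{proof}

We come to the main statement of this section. It concerns polynomials that sum to $1$ and look non-negative when tested against squares of low degree. The trivial bound on their norm is $\|f\|_*\le M$.

\begin{theorem}\label{t_pos}
There is an absolute integer constant $C\ge3$ for which the following holds. Let $k\ge\max\{c,2\}$, and let $f:\Omega\to\R^M$ have degree at most $k$. Suppose that $\sum_af_a\equiv1$, that $\|f_a\|_2\le1$ for all $a$, and that
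\begin{equation}\label{e_pseudo}
\E[f_a\,p^2]\ge-\frac{\|p\|_4^2}{100M}
\end{equation}
for all $a$ and all real $p$ of degree at most $k^C$. Then $\|f\|_*\le2$.
\end{theorem}

\begin{proof}
Write $\Lambda=\Lambda_f$ and $\mu=\|f\|_*$. Let $s_a=-1$ where $f_a<0$ and $s_a=1$ elsewhere, and let $u_a=\Lambda\cdot\mathbf 1[f_a<0]$. Since $\sum_af_a=1$, we have $\Lambda^2=\Lambda-2\sum_af_au_a$. Thus
\begin{equation}\label{e_mu}
\mu^2\le\mu-2\sum_a\E[f_au_a].
\end{equation}
We will replace $u_a$ by the square of a polynomial. Let $\varepsilon=10^{-6}$, $t=\varepsilon/(2k^2)$ and $T=T_{1-t}$. Take a $(1-t)$-correlated pair $(w,w')$. Unprimed functions below are evaluated at $w$, and primed ones at $w'$.

\paragraph{Stage 1: stability of $u_a$.}
By the symmetry of the pair and Lemma~\ref{l_smooth}(a),
\[
\E\sum_af_as_a'\Lambda'=\E\sum_a(Tf_a)s_a\Lambda\ge\mu^2-\|f-Tf\|_*\,\mu\ge(1-\varepsilon)\mu^2.
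\]
Let $\Theta=\sum_{a:\,s_a\ne s_a'}|f_a|$. The left-hand side equals $\E[\Lambda\Lambda']-2\E[\Theta\Lambda']$, and $\E[\Lambda\Lambda']\le\mu^2$. It follows that
\[
\E[\Theta\Lambda']\le\varepsilon\mu^2/2\qquad\text{and}\qquad\E(\Lambda-\Lambda')^2\le2\varepsilon\mu^2.
\]
As $|u_a-u_a'|\le|\Lambda-\Lambda'|+\Lambda'\,\mathbf 1[s_a\ne s_a']$, we obtain
\begin{equation}\label{e_stable}
\sum_a\E\big[|f_a|\,|u_a-u_a'|\big]\le\E\big[\Lambda\,|\Lambda-\Lambda'|\big]+\E[\Theta\Lambda']\le2\sqrt\varepsilon\,\mu^2.
\end{equation}

\paragraph{Stage 2: smoothing the square root.}
Let $v_a=T\sqrt{u_a}$. By Jensen's inequality,
\[
(\sqrt{u_a}-v_a)^2\le\E\big[|u_a-u_a'|\ \big|\ w\big]
\qquad\text{and}\qquad
(\sqrt{u_a}+v_a)^2\le2\Lambda+2T\Lambda.
\]
The Cauchy--Schwarz inequality with weights $|f_a|$, together with~\eqref{e_stable}, gives
\begin{equation}\label{e_square}
\sum_a\E\big[|f_a|\,|u_a-v_a^2|\big]
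\le\big(2\sqrt\varepsilon\,\mu^2\big)^{1/2}\big(\E[\Lambda(2\Lambda+2T\Lambda)]\big)^{1/2}
\le2^{3/2}\varepsilon^{1/4}\mu^2\le\frac{\mu^2}8.
\end{equation}

\paragraph{Completion.}
We have $\|v_a\|_4\le\|\sqrt{u_a}\|_4\le\sqrt\mu$. Also $1/t\le k^{23}$ and $M\le2^k$. So, if $C$ is a large enough constant, Lemma~\ref{l_approx} provides $p_a$ of degree at most $k^C$ with $\|p_a-v_a\|_4\le\sqrt\mu/(100M)$. In particular $\|p_a\|_4\le2\sqrt\mu$. By~\eqref{e_pseudo} and H\"older's inequality,
\[
\E[f_av_a^2]\ge\E[f_ap_a^2]-\|f_a\|_2\,\|p_a-v_a\|_4\,\|p_a+v_a\|_4\ge-\frac{7\mu}{100M}.
\]
Combining this with~\eqref{e_mu} and~\eqref{e_square} yields $\mu^2\le1.14\,\mu+\mu^2/4$. Hence $\mu\le2$.
\end{proof}

\section{The $\RIIp$-complexity of $\TS$: a lower bound}

Let $C$ be the constant of Theorem~\ref{t_pos}, and set
\[
\gamma=\frac1{100C},\qquad c=\lfloor N^\gamma\rfloor,\qquad M=2^c,\qquad r=2c+10,\qquad k=9r,\qquad K=4k^C.
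\]
We will show that messages of $c$ bits do not suffice. Throughout, $N$ is large enough that $r\le N-2$ and $Kr\le400N$.

We begin with the product space. Let $I$ be the set of all places of $\cF$ of degree at most $r$. For $P\in I$ put $e_P=\lfloor r/\deg P\rfloor$ and
\[
\Omega_P=\big(\mathfrak m_P^{-D_P}\big/\mathfrak m_P^{\,e_P-D_P}\big)^{3\times3},\qquad\Omega=\prod_{P\in I}\Omega_P,
\]
where $D_P$ is the coefficient of $P$ in $D$. Let $\iota:\cC\to\Omega$ be the natural linear map. Thus coordinate $P$ of $\iota(x)$ records the first $e_P$ terms of the local expansion of $x$ at $P$.

Each $\sigma\in G$ permutes $I$ and maps $\Omega_P$ isomorphically onto $\Omega_{\sigma P}$. So a twist $\alpha=(\sigma,\tau)$ acts on $\Omega$ by $\alpha w=\sigma w+\iota(\tau)$, and $\iota(\alpha x)=\alpha\,\iota(x)$. Composition with a twist preserves the degree of a function on $\Omega$.

\begin{lemma}\label{l_indep}
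Every orbit of $G$ on $I$ has at least $R:=N/r$ elements. For uniform $x\in\cC$, any $K$ coordinates of $\iota(x)$ are jointly uniform. Consequently,
\begin{equation}\label{e_match}
\E_{x\in\cC}h(\iota(x))=\E_{w\in\Omega}h(w)\qquad\text{for every $h$ of degree at most $K$.}
\end{equation}
\end{lemma}

\begin{proof}
The first claim follows from the bound on stabilisers in Lemma~\ref{l_curve}. For the second, take $J\subseteq I$ with $|J|\le K$, and let $B_J=\sum_{P\in J}e_PP$. Then $\deg B_J\le Kr\le400N$. The map
\[
\cL(D)\to\prod_{P\in J}\mathfrak m_P^{-D_P}\big/\mathfrak m_P^{\,e_P-D_P}
\]
has kernel $\cL(D-B_J)$, and its target has dimension $\deg B_J$. Since $\deg(D-B_J)>200N$, the map is onto by~\eqref{e_RR}. Apply this to each of the nine entries.
\end{proof}

\subsection{From messages to polynomials}

Let $\nu$ be the distribution of the matrix $z=uv^{\mathsf T}\in\cC$, where $u\in\cL(D_1)^3$ and $v\in\cL(D_2)^3$ are independent uniform column vectors. It is invariant under $G$ and under $z\mapsto-z$. We show that a character of $\cC$ can survive this noise only if it depends on few coordinates.

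The next lemma is a version of the determinantal description of secant varieties of curves, studied in~\cite{EKS88,R94}. The proof is the classical base-point-free pencil trick.

\begin{lemma}\label{l_rank}
Let $\lambda$ be a linear functional on $\cL(D)$. If the bilinear form $(u,v)\mapsto\lambda(uv)$ on $\cL(D_1)\times\cL(D_2)$ has rank at most $r$, then $\lambda$ vanishes on $\cL(D-B)$ for some effective divisor $B$ of degree at most $r$.
\end{lemma}

\begin{proof}
Let $W\subseteq\cL(D_1)$ be the left kernel of the form. Then $\dim W\ge101N-r>100N+1$. Let $E$ be the smallest divisor with $W\subseteq\cL(E)$, and write $E=D_1-B$, where $B$ is effective. By~\eqref{e_RR}, $\deg E>200N$ and $101N-\deg B=\dim\cL(E)\ge101N-r$. So $\deg B\le r$.

It remains to show that the products $uv$, with $u\in W$ and $v\in\cL(D_2)$, span $\cL(E+D_2)=\cL(D-B)$. This can be checked after extending the constants to the algebraic closure of $\F_q$. By the minimality of $E$, at each place $P$ some element of $W$ has valuation exactly $-E_P$. Any non-zero $u_1\in W$ has this valuation at all but finitely many places. As the field of constants is now infinite, some non-zero $u_2\in W$ has it at all the remaining places.

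Consider the map $\cL(D_2)^2\to\cL(E+D_2)$ given by $(v_1,v_2)\mapsto u_1v_1+u_2v_2$. An element of its kernel has the form $(u_2h,-u_1h)$, and the choice of $u_1,u_2$ forces $h\in\cL(D_2-E)$. Since $\deg(D_2-E)\ge201N$, the kernel has dimension at most $302N-\deg E$ by~\eqref{e_RR}. The image therefore has dimension at least
\[
604N-(302N-\deg E)=302N+\deg E=\dim\cL(E+D_2).\qedhere
\]
\end{proof}

For a character $\chi$ of $\cC$, write $\hat\nu(\chi)=\E_{z\sim\nu}\chi(z)$.

\begin{corollary}\label{c_sparse}
If $|\hat\nu(\chi)|\ge q^{-r}$, then $\chi=\tilde\chi\circ\iota$ for a character $\tilde\chi$ of $\Omega$ that depends on at most $k$ coordinates.
\end{corollary}

\begin{proof}
Fix a non-trivial additive character $\psi$ of $\F_q$, and write $\chi(x)=\psi\big(\sum_{s,t\in[3]}\lambda_{st}(x_{st})\big)$ with linear functionals $\lambda_{st}$. Then $\hat\nu(\chi)=q^{-d}$, where $d$ is the rank of the bilinear form $\sum_{s,t}\lambda_{st}(u_sv_t)$. Each of its nine blocks has rank at most $d\le r$.

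By Lemma~\ref{l_rank}, $\lambda_{st}$ vanishes on $\cL(D-B)$ for an effective $B$ of degree at most $r$. The support $J$ of $B$ consists of at most $r$ places, all of them in $I$, and $B\le B_J$. So $\lambda_{st}(x_{st})$ is a linear function of the coordinates of $\iota(x)$ that belong to $J$. In total at most $9r=k$ coordinates are involved.
\end{proof}

For a message function $A:\cC\to[M]$, define its smoothed version by
\[
\bar A_a(x)=\Pr_{z\sim\nu}[A(x+z)=a].
\]

\begin{theorem}\label{t_lift}
For every $A:\cC\to[M]$ there is $f:\Omega\to\R^M$ of degree at most $k$ such that $\|f\|_*\le2$ and, for all $a$,
\[
\E f_a=\Pr_x[A(x)=a],\qquad\|f_a\circ\iota\|_2\le1,\qquad\|f_a\circ\iota-\bar A_a\|_2\le q^{-r}.
\]
\end{theorem}

\begin{proof}
Expand $\mathbf 1[A(x)=a]=\sum_\chi\hat A_a(\chi)\chi(x)$, so that $\bar A_a=\sum_\chi\hat\nu(\chi)\hat A_a(\chi)\chi$. Choose the characters $\tilde\chi$ of Corollary~\ref{c_sparse} independently of $a$, taking $\tilde\chi=1$ for $\chi=1$. Define
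\[
f_a=\operatorname{Re}\sum_{\chi:\ |\hat\nu(\chi)|\ge q^{-r}}\hat\nu(\chi)\hat A_a(\chi)\,\tilde\chi.
\]
The three displayed properties follow from Parseval's identity and~\eqref{e_match}. Likewise $\|f_a\|_2=\|f_a\circ\iota\|_2\le1$. Since $\sum_a\hat A_a(\chi)=0$ for $\chi\ne1$, we have $\sum_af_a\equiv1$.

Let $p$ be real, of degree at most $k^C$. Both $f_ap^2$ and $p^4$ have degree at most $K$. By~\eqref{e_match} and $\bar A_a\ge0$,
\[
\E_\Omega[f_ap^2]=\E_{\cC}\big[(f_a\circ\iota)(p\circ\iota)^2\big]
\ge-\|f_a\circ\iota-\bar A_a\|_2\,\|p\circ\iota\|_4^2
\ge-q^{-r}\|p\|_4^2.
\]
As $q^{-r}\le1/(100M)$, Theorem~\ref{t_pos} gives $\|f\|_*\le2$.
\end{proof}

\subsection{Twisting decorrelates bounded polynomials}

On the product space the noise can be increased continuously. We use this to prove the following statement, in which $f^i$ may depend on $i$ but not on $j$, and $g^j$ may depend on $j$ but not on $i$.

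\begin{theorem}\label{t_decor}
For $i,j\in[m]$, let $f^i,g^j:\Omega\to\R^M$ have degree at most $k$ and satisfy $\|f^i\|_*,\|g^j\|_*\le2$. Then, as $N\to\infty$,
\[
\E_{i,j}\sum_{a,b}\Big|\E\big[f^i_a\cdot(g^j_b\circ\alpha_{ij})\big]-\E[f^i_a]\,\E[g^j_b]\Big|\le\frac1{10}+o(1).
\]
\end{theorem}

\begin{proof}
Define the $M\times M$ matrices
\[
Q_{ij}(\zeta)=\Big(\E\big[f^i_a\cdot T_\zeta(g^j_b\circ\alpha_{ij})\big]\Big)_{a,b},
\]
and let $\|\cdot\|_1$ denote the sum of the absolute values of the entries. We have to bound the average of $\|Q_{ij}(1)-Q_{ij}(0)\|_1$.

Each $Q_{ij}$ is a polynomial of degree at most $k$, and $\|Q_{ij}(\zeta)\|_1\le\|f^i\|_*\|g^j\|_*\le4$ on $[0,1]$. Fact~\ref{f_Markov} gives $\|Q_{ij}'(\zeta)\|_1\le8k^2$. With $\delta=1/(160k^2)$, the intervals $[0,\delta]$ and $[1-\delta,1]$ together contribute at most $1/10$. It remains to prove that $\E_{i,j}\|Q_{ij}'(\zeta)\|_1\in o(1)$, uniformly for $\zeta\in[\delta,1-\delta]$.

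By Lemma~\ref{l_smooth}(c), all the norms $\|\Delta_{f^i}\|_2$ and $\|\Delta_{g^j}\|_2$ are at most
\[
L:=16k^2\sqrt{c+1}.
\]

\paragraph{Stage 1: bounding the derivative by one inner product.}
For $f:\Omega\to\R^M$ define $U_f:\Omega\to\R^{I\times I}$ by
\[
U_f(w)=\sum_a\frac{\nabla f_a(w)\,\nabla f_a(w)^{\mathsf T}}{|\nabla f_a(w)|},
\]
omitting the terms whose gradient is zero. Give the matrix-valued functions the inner product $\ip UV=\E_w\sum_{P,P'}U(w)_{PP'}V(w)_{PP'}$. The Frobenius norm of $U_f(w)$ is at most $\Delta_f(w)$, so $U_{f^i}$ and $U_{g^j}$ have norm at most $L$.

For a twist $\alpha=(\sigma,\tau)$, let $V^\alpha(w)_{PP'}=V(\alpha w)_{\sigma P,\sigma P'}$. Since $\nabla_P(g\circ\alpha)=(\nabla_{\sigma P}\,g)\circ\alpha$, we have
\[
U_{g\circ\alpha}=U_g^\alpha\qquad\text{and}\qquad\Delta_{g\circ\alpha}=\Delta_g\circ\alpha.
\]

The operator $\sum_P\nabla_P$ multiplies $f^{=J}$ by $|J|$, and each $\nabla_P$ is a projection that commutes with $T_\zeta$. Hence, for a $\zeta$-correlated pair $(w,w')$,
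\[
\zeta\,Q_{ij}'(\zeta)_{ab}=\E\big\langle\nabla f^i_a(w),\ \nabla(g^j_b\circ\alpha_{ij})(w')\big\rangle.
\]
For non-zero vectors $x_a,y_b$, the Cauchy--Schwarz inequality gives
\[
\sum_{a,b}|\ip{x_a}{y_b}|\le\Big(\sum_{a,b}|x_a||y_b|\Big)^{1/2}\Big(\sum_{a,b}\frac{\ip{x_a}{y_b}^2}{|x_a||y_b|}\Big)^{1/2}.
\]
Apply this to the gradients, and use Cauchy--Schwarz again for the expectation over $i,j,w,w'$. The result is
\begin{equation}\label{e_deriv}
\E_{i,j}\|Q_{ij}'(\zeta)\|_1\le\frac L\delta\Big(\E_{i,j}\big\langle T_\zeta U_{f^i},\ U_{g^j}^{\alpha_{ij}}\big\rangle\Big)^{1/2}.
\end{equation}

\paragraph{Stage 2: averaging over the translations.}
The formula $\rho(\alpha)V=V^{\alpha^{-1}}$ defines an orthogonal representation of $\Gamma$, and $\ip U{V^\alpha}=\ip{\rho(\alpha)U}V$. By Lemma~\ref{l_table}, replacing $\alpha_{ij}$ in~\eqref{e_deriv} by a uniform $\alpha\in\Gamma$ changes the average of the inner products by at most $4L^2/N$.

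Fix $f=f^i$ and $g=g^j$, and let $\bar U_f,\bar U_g$ be the means of $U_f,U_g$. Expand $U_g$ in the characters of $\Omega$, and average it over the translations by $\iota(\tau)$, $\tau\in\cC$. By Lemma~\ref{l_indep}, this removes every non-trivial character that depends on at most $K$ coordinates. What is left is $\bar U_g$ plus a function of norm at most $L$ whose components all have degree greater than $K$. The action of $\sigma$ preserves degrees, so
\begin{equation}\label{e_trans}
\E_{\alpha\in\Gamma}\ip{T_\zeta U_f}{U_g^\alpha}\le\E_{\sigma\in G}\ip{\bar U_f}{\bar U_g^\sigma}+\zeta^KL^2.
\end{equation}

\paragraph{Stage 3: averaging over the automorphisms.}
For $v\in\R^I$ write $v^\sigma_P=v_{\sigma P}$. We claim that
\begin{equation}\label{e_vector}
\E_\sigma\E_w\sum_a|\ip{\nabla f_a(w)}{v^\sigma}|\le2LR^{-1/4}\,|v|.
\end{equation}
Assume that $|v|=1$, and let $\theta=R^{-1/4}$. Call $P$ \emph{heavy} if $|v_P|>\theta$, and split $v$ into its heavy and light parts.

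By Lemma~\ref{l_smooth}(b), the light part contributes at most $8k^2\theta\le L\theta$ for every $\sigma$. For a fixed $P$, the place $\sigma^{-1}P$ is uniform on an orbit of size at least $R$, so
\[
\E_\sigma|\nabla_{\sigma^{-1}P}f_a(w)|\le|\nabla f_a(w)|/\sqrt R.
\]
The sum of $|v_P|$ over the heavy places is at most $1/\theta$. Thus the heavy part contributes at most $\E[\Delta_f]/(\theta\sqrt R)\le L\theta$. This proves~\eqref{e_vector}.

Now let $w$ and $w'$ be independent and uniform. Using $\ip xy^2/(|x||y|)\le|\ip xy|$, and then~\eqref{e_vector} with $v=\nabla g_b(w')$, we get
\begin{equation}\label{e_auto}
\E_\sigma\ip{\bar U_f}{\bar U_g^\sigma}
\le\E_{w'}\sum_b\E_\sigma\E_w\sum_a\big|\ip{\nabla f_a(w)}{(\nabla g_b(w'))^\sigma}\big|
\le2L^2R^{-1/4}.
\end{equation}

\paragraph{Completion.}
Together, \eqref{e_deriv}, \eqref{e_trans} and~\eqref{e_auto} give
\[
\E_{i,j}\|Q_{ij}'(\zeta)\|_1\le\frac{L^2}\delta\Big(\frac4N+e^{-\delta K}+2R^{-1/4}\Big)^{1/2}.
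\]
Here $L^2/\delta\in O(k^7)$ and $\delta K\ge k/40$. Also $k\in\Theta(N^\gamma)$ and $R\in\Theta(N^{1-\gamma})$, with $\gamma<1/100$. So the right-hand side tends to zero.
\end{proof}

We can now prove the classical lower bound.

\begin{theorem}\label{t_lower}
$\RIIp(\TS)\in\Omega(n^\gamma)$.
\end{theorem}

\begin{proof}
Consider two input distributions. In both, $i$, $j$ and $x$ are uniform and independent.
\begin{itemize}
\item Under $\mu_1$, let $y=\alpha_{ij}x+z+z'$, where $z,z'\sim\nu$ are independent. The matrix $z+z'$ has rank at most $2$ over $\cF$, so $\TS=1$ always.
\item Under $\mu_0$, let $y$ be uniform and independent of everything else. The entries of $\alpha_{ij}x-y$ are then independent and uniform in $\cL(D)$. By the Schwartz--Zippel lemma over $\cF$, we have $\TS=1$ with probability at most $3/|\cL(D)|\in o(1)$.
\end{itemize}

Suppose that an $\RIIp$-protocol computes $\TS$ with messages of $c$ bits. Its acceptance probabilities under $\mu_1$ and $\mu_0$ differ by at least $1/3-o(1)$, and this remains true for some fixed value of all its randomness. The messages are then $A^i(x)$ and $B^j(y)$, for functions $A^i,B^j:\cC\to[M]$. Consequently,
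\begin{equation}\label{e_gap}
\E_{i,j}\sum_{a,b}\Big|\Pr_{\mu_1}[A^i=a,\,B^j=b\mid i,j]-\Pr_{\mu_0}[A^i=a,\,B^j=b\mid i,j]\Big|\ge\frac23-o(1).
\end{equation}

Let $f^i$ and $g^j$ be the polynomials that Theorem~\ref{t_lift} assigns to $A^i$ and $B^j$. The probability under $\mu_0$ in~\eqref{e_gap} is exactly $\E[f^i_a]\,\E[g^j_b]$.

To evaluate the probability under $\mu_1$, write $\alpha_{ij}=(\sigma,\tau)$, and put $z''=-\sigma^{-1}z$ and $x_0=x-z''$. Then $x_0,z'',z'$ are independent, $x_0$ is uniform and $z''\sim\nu$. Moreover, $x=x_0+z''$ and $y=\alpha_{ij}x_0+z'$. Hence
\[
\Pr_{\mu_1}[A^i=a,\,B^j=b\mid i,j]=\E_{x_0\in\cC}\big[\bar A^i_a(x_0)\,\bar B^j_b(\alpha_{ij}x_0)\big].
\]
By Theorem~\ref{t_lift} and Cauchy--Schwarz, this is within $2q^{-r}$ of
\[
\E_{x_0\in\cC}\big[f^i_a(\iota(x_0))\,g^j_b(\alpha_{ij}\iota(x_0))\big]=\E_\Omega\big[f^i_a\cdot(g^j_b\circ\alpha_{ij})\big],
\]
where the equality is~\eqref{e_match}, as $2k\le K$.

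Summed over $a$ and $b$, these errors amount to at most $2M^2q^{-r}\le2^{-9}$. By Theorem~\ref{t_decor}, the left-hand side of~\eqref{e_gap} is at most $2^{-9}+1/10+o(1)$. This is a contradiction for large $N$. So the cost of every protocol is at least $c=\lfloor N^\gamma\rfloor$, and $N\in\Theta(n)$.
\end{proof}

\section{Conclusions}

Corollary~\ref{c_upper} and Theorem~\ref{t_lower} together prove Theorem~\ref{t_main}:
\[
\QII(\TS)\in O(\log n)\qquad\text{and}\qquad\RIIp(\TS)\in n^{\Omega(1)}.
\]
Thus bare quantum simultaneous messages can be exponentially shorter than classical ones for a total function, even when the classical players share randomness.

The second question of~\cite{G19} is not settled here. The function $\TS$ has a classical one-way protocol of cost $O(\log n)$: Alice sends $i$, a random place $P\in S$ and $x(P)$, and Bob checks the determinant at $\sigma P$. Three questions seem natural.
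\begin{itemize}
\item Is there a Boolean function, partial or total, with an efficient $\QII$-protocol but no efficient classical one-way protocol?
\item How large can $\gamma$ be in Theorem~\ref{t_main}? Our proof gives a small constant.
\item Our curves come from class field theory, and we make no claim about constructing them efficiently. Does the separation also hold for an elementary function, such as exact equality under a suitable table of twists?
\end{itemize}

\end{document}
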